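# The Berkovich space of a separably rationally connected variety

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Berkovich space of a smooth projective separably rationally connected variety over an algebraically closed non-archimedean field of any characteristic is 2-connected. We deduce that in dimension at most three it is contractible, over any non-archimedean field, and that a fibration with such fibres induces a homotopy equivalence. This answers a question of Brown and Foster in relative dimension at most three.

## 0. Introduction

The Berkovich space $X^{\rm an}$ of a smooth projective variety over a non-archimedean field reflects the way in which $X$ degenerates. If $X$ has a strictly semistable model, then $X^{\rm an}$ retracts onto the dual complex of the special fibre [Ber99]. Hrushovski and Loeser proved that, with or without such a model, it has the homotopy type of a finite simplicial complex [HL16].

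This complex is contractible when $X$ is a projective space, and one expects the same whenever $X$ contains enough rational curves. We take this to mean that $X$ is *separably rationally connected*: it is geometrically connected and, over an algebraic closure, there is a morphism $\varphi\colon\mathbf P^1\to X$ which is *very free*, that is, such that $\varphi^*T_X$ is ample. In characteristic zero this is ordinary rational connectedness.

De Fernex, Kollár and Xu proved that the dual complex of a degeneration of complex rationally connected varieties is contractible [dFKX17]. Brown and Foster then treated the field $\kappa((t))$, with $\kappa$ algebraically closed of characteristic zero [BF19]. They showed that a rationally connected variety has a contractible Berkovich space, and that a morphism with rationally connected general fibre induces a homotopy equivalence. Burke has recently extended the results on dual complexes to complex varieties of klt type [Bur26].

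All these works rest on resolution of singularities and on the minimal model program. Brown and Foster ask in their introduction whether their theorems hold over more general non-archimedean fields.

Our aim is to study this question with no hypothesis on the characteristic, the main case being that of a field of characteristic $p$. Let $k$ be a complete, non-trivially valued non-archimedean field, and let $X$ be a smooth projective separably rationally connected $k$-variety. We prove the following.

(a) If $k$ is algebraically closed, then $\pi_1(X^{\rm an})=\pi_2(X^{\rm an})=0$, whatever the dimension of $X$ (Theorem 5.2.1).

(b) If $\dim X\leq 3$, then $X^{\rm an}$ is contractible (Theorem 5.2.2).

(c) A dominant morphism of smooth projective $k$-varieties whose generic fibre is smooth, separably rationally connected and of dimension at most $3$ induces a homotopy equivalence of Berkovich spaces (Theorem 5.2.3).

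The question is thus settled in relative dimension at most three. We do not settle it in higher dimension: there we obtain (a), and the finiteness of the reduced homology groups.

The difficulty lies in torsion. Rational acyclicity and simple connectedness follow from classical arguments (5.1.1). But the rational curves joining the generic point of $X$ to a fixed point are only defined over a finite extension, and so they say nothing about classes killed by its degree. Torsion does occur in nearby situations, for instance in dual complexes of rational singularities [Pay13].

Here is an outline of the proof of (a). Let $\ell$ be any prime, and let $\alpha\in H^2(X^{\rm an},\mathbf Z/\ell)$. We regard $\alpha$ as an algebraic gerbe on $X$. On a curve mapping to $X$ this gerbe has finitely many trivializations. Some of them are *topological*, and there is exactly one of these when the curve has good reduction.

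**Curves with general moduli.** Consider a family of curves in $X$ whose base dominates the moduli space of curves. The base then contains complete-intersection loci all of whose Berkovich points have good reduction. This forces the unique topological trivialization to be given by an algebraic section. A connectedness argument shows that this section stays topological at the curves with bad reduction (Proposition 3.2.1).

**Complete intersection curves.** Curves in $X$ acquire general moduli once enough rational curves are attached to them. We obtain in this way an étale trivialization on $X$ which is topological on every sufficiently general complete intersection curve (Corollary 4.2.2). We finally show that such a trivialization is topological on $X$, so that $\alpha=0$ (Proposition 4.3.2).

We end with three remarks.

◇ No model of $X$ is chosen at any point. Stable reduction of curves is the only degeneration theorem used in the proof of the vanishing of $\alpha$.

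◇ The technique of combs is due to Kollár, Miyaoka and Mori [KMM92]. We use it in the form given by Graber, Harris and Starr [GHS03]; see [KT23] for recent developments in arbitrary characteristic. The construction of complete curves in $M_g$ from the Satake compactification is classical [Oor74].

◇ The restriction to degree $2$ comes from the fact that the trivializations of a gerbe along a family of curves form an étale scheme. We have no substitute for this in higher degree.

## 1. Generalities

Throughout, $k$ is a field which is complete for a non-trivial non-archimedean absolute value. We write $k^\circ$ for its valuation ring and $\tilde k$ for its residue field. A *variety* is a separated scheme of finite type over a field. The notation $H^i(V^{\rm an},\cdot)$ refers to the underlying topological space; étale cohomology carries a subscript.

### 1.1. The topology of analytifications

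**1.1.1.** Let $V$ be a quasi-projective $k$-variety. We use the following results of [HL16, Chapters 12 and 14].

(a) The space $V^{\rm an}$ is locally contractible and has the homotopy type of a finite simplicial complex.

(b) There is a finite Galois extension $k'$ of $k$ such that $V_K^{\rm an}\to V_{k'}^{\rm an}$ is a homotopy equivalence for every complete extension $K$ of $k'$.

(c) If $V$ is smooth and $U\subset V$ is a dense open subset, then $U^{\rm an}\to V^{\rm an}$ is a homotopy equivalence.

**1.1.2.** We also use freely the following facts from [Ber90, Chapter 3].

◇ The space $V^{\rm an}$ has dimension at most $\dim V$, and it is connected if $V$ is.

◇ A connected normal analytic space remains connected when a nowhere dense Zariski-closed subset is removed.

◇ A finite surjective morphism from an irreducible variety to a normal variety induces an open map.

### 1.2. Local characters

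**1.2.1.** We fix a prime $\ell$, which may be the characteristic of $k$, and we put $\Lambda=\mathbf Z/\ell$. Let $Y$ be an analytic space, and let $\epsilon$ be the morphism from its étale site to its underlying topological space. The stalk of $R^1\epsilon_*\Lambda$ at $y$ is the Galois cohomology group $H^1(\mathscr H(y),\Lambda)$ [Ber93, §4.2].

A *local character* on $Y$ is a global section of $R^1\epsilon_*\Lambda$. In other words, it is a family of classes $s(y)\in H^1(\mathscr H(y),\Lambda)$ which comes from an étale $\Lambda$-torsor in a neighbourhood of each point. Its support is closed, and it can be pulled back along morphisms and extensions of the ground field.

Recall that the absolute Galois group of an algebraic extension of a complete field is unchanged by completion.

### 1.3. Generic linear sections

**1.3.1.** We use Bertini's theorem in the following form [Jou83, §6]. Let $Y$ be an irreducible variety over an algebraically closed field, and let $Y\to\mathbf P^N$ be a morphism whose image has dimension $e$. The inverse image of the geometric generic linear subspace of codimension $r$ is non-empty if $r\leq e$, and irreducible if $r<e$.

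**1.3.2.** Suppose that $k$ is algebraically closed, and fix $r$ and $N$. Let $K_0$ be the completion, for the Gauss norm, of
$$k(u_{ij})_{1\leq i\leq r,\ 0\leq j\leq N},$$
and let $K$ be its completed algebraic closure.

Let $F$ be a complete extension of $k$, and let $y_1,\dots,y_N\in F^\circ$. We denote by $e$ the transcendence degree of $\tilde k(\tilde y_1,\dots,\tilde y_N)$ over $\tilde k$. Let $F'$ be the completion of $F(u_{ij})_{j\geq1}$ for the Gauss norm. In $F'$ we put
$$u_{i0}=-\sum_{j\geq1}u_{ij}y_j .$$

**1.3.3. Lemma.**

*(1) If $e\geq r$, these formulas define an isometric embedding $K_0\hookrightarrow F'$.*

*(2) Suppose that $e>r$, that $|k^\times|=\mathbf R_{>0}$, that $\tilde F$ is finitely generated over $\tilde k$, and that the $d\tilde y_j$ span a subspace of dimension at least $r$ in $\Omega_{\tilde F/\tilde k}$. Then $F'\otimes_{K_0}K_1$ is a field for every algebraic extension $K_1$ of $K_0$.*

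*Proof.* Apply 1.3.1 to a model of $\tilde k(\tilde y)$ and the morphism $(1:\tilde y_1:\dots:\tilde y_N)$. The non-emptiness statement says that the $\tilde u_{ij}$, for $j\geq0$, are algebraically independent over $\tilde k$. This proves (1).

For (2), note that $\tilde F'$ is the function field of the incidence variety attached to a model of $\tilde F$. By 1.3.1 it is geometrically irreducible over $\tilde K_0$.

It is also separable over $\tilde K_0$. Indeed, modulo the $d\tilde u_{ij}$ with $j\geq1$, we have
$$d\tilde u_{i0}=-\sum_j\tilde u_{ij}\,d\tilde y_j,$$
and these $r$ generic linear combinations are independent. Hence $\tilde F'/\tilde K_0$ is a regular extension.

We may assume that $K_1/K_0$ is finite. The field $K_0$ is stable [BGR84, §5.3.2] and its value group is divisible, so $K_1$ has an orthonormal basis over $K_0$. The reduction of the tensor norm on $F'\otimes_{K_0}K_1$ is therefore $\tilde F'\otimes_{\tilde K_0}\tilde K_1$, which is a field. So this norm is multiplicative, and the finite $F'$-algebra $F'\otimes_{K_0}K_1$ is a field. ∎

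## 2. Trivializations along curves

In Sections 2, 3 and 4 the field $k$ is algebraically closed. We fix a projective $k$-variety $X$ and a class $\alpha\in H^2(X^{\rm an},\Lambda)$.

### 2.1. Topological trivializations

**2.1.1.** Choose a $\Lambda$-gerbe $\mathscr G_0$ of class $\alpha$ on the topological space $X^{\rm an}$. For proper varieties, algebraic and analytic étale cohomology agree with arbitrary torsion coefficients [Ber93, §7.1]. We may therefore fix a $\Lambda$-gerbe $\mathscr G$ on $X_{\text{ét}}$ and an equivalence $\mathscr G^{\rm an}\simeq\epsilon^*\mathscr G_0$.

**2.1.2.** Let $Y$ be a variety over a complete extension of $k$, equipped with a $k$-morphism to $X$. A *trivialization* on $Y$ is a global object $\tau$ of the pull-back of $\mathscr G$.

Locally on $Y^{\rm an}$ we can choose an object $\tau_0$ of $\mathscr G_0$, and $\operatorname{Isom}(\tau_0,\tau)$ is then an étale torsor. Two choices of $\tau_0$ are locally isomorphic, so these torsors define a local character $s_\tau$ on $Y^{\rm an}$. Its formation commutes with pull-back.

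We call $\tau$ *topological* if $s_\tau=0$. This means exactly that $\tau^{\rm an}$ comes from a global object of the pull-back of $\mathscr G_0$ to $Y^{\rm an}$. In particular, if there is a topological trivialization on $X$, then $\alpha=0$.

**2.1.3.** By a *nodal curve* we mean a proper, geometrically connected curve with at worst nodes. Let $C$ be a nodal curve over an algebraically closed complete extension of $k$, mapping to $X$. Write $\mathrm T(C)$ for the set of isomorphism classes of trivializations on $C$, and $\mathrm S(C)\subset\mathrm T(C)$ for the subset of topological ones.

Since $C^{\rm an}$ has dimension $1$, the gerbe $\mathscr G_0$ is trivial on it. By the comparison theorem, $\mathrm T(C)$ is a torsor under $H^1_{\text{ét}}(C,\Lambda)$, and $\mathrm S(C)$ is an orbit of the subgroup $H^1(C^{\rm an},\Lambda)$. Thus
$$\#\mathrm S(C)=\ell^{\,b(C)},$$
where $b(C)$ is the first Betti number of $C^{\rm an}$.

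If $C$ has arithmetic genus at least $2$, then $b(C)$ is the first Betti number of the dual graph of the stable reduction of the stabilization of $C$ ([Ber90, §4.3], [ACP15]). The sets $\mathrm T(C)$ and $\mathrm S(C)$ do not change under extension of the algebraically closed ground field.

### 2.2. Families of curves

**2.2.1.** Let $H$ be a $k$-variety, and let $\pi\colon\mathcal C\to H$ be a flat proper family of nodal curves, with a morphism $\mathcal C\to X$. Let $\mathscr T$ be the étale sheaf on $H$ associated with the presheaf of isomorphism classes of trivializations on $\mathcal C$.

By proper base change, $\mathscr T$ is a torsor under the constructible sheaf $R^1\pi_*\Lambda$. Its formation commutes with base change, and its geometric fibres are the sets $\mathrm T(C_h)$.

The fibres of $\pi$ are geometrically reduced and connected, so the specialization maps of $R^1\pi_*\Lambda$ are injective [SGA1, X.2.4]. The étale algebraic space representing $\mathscr T$ is therefore separated, and hence is a scheme. Thus $\mathscr T\to H$ is a separated étale morphism of varieties.

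**2.2.2.** A point $t\in\mathscr T^{\rm an}$ determines a curve over the completed algebraic closure of $\mathscr H(t)$, together with a class of trivializations on it. We let $\mathscr S\subset\mathscr T^{\rm an}$ be the set of points for which this class is topological. For $h\in H^{\rm an}$ we write $b(h)$ for the Betti number of the geometric fibre. Exactly $\ell^{b(h)}$ geometric points over $h$ belong to $\mathscr S$.

**2.2.3. Lemma.**

*(1) The set $\mathscr S$ is open in $\mathscr T^{\rm an}$.*

*(2) Suppose that $\mathscr T\to H$ is finite, and let $J\subset H^{\rm an}$ be a subset on which $b$ is constant. Then $\mathscr S$ meets the inverse image of $J$ in an open and closed subset of it.*

*Proof.* Étale maps are open. To prove (1), we may thus assume that there is a trivialization $\tau$ on $\mathcal C$ which is topological on the geometric fibre over a point $h\in H^{\rm an}$. We must show that the same holds near $h$.

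We claim that $s_\tau$ vanishes on $(C_h\otimes L)^{\rm an}$ for some finite separable extension $L$ of $\mathscr H(h)$. Otherwise the supports of $s_\tau$ on these spaces form an inverse system of non-empty compact sets. A point of its limit is a point of the geometric fibre, and $s_\tau$ is non-zero there by the last sentence of 1.2.1. This proves the claim.

Choose an étale morphism of analytic germs $(H',h')\to(H^{\rm an},h)$ with $\mathscr H(h')=L$ [Ber93, §3.4]. The support of $s_\tau$ in $\mathcal C^{\rm an}\times_{H^{\rm an}}H'$ is closed. By properness its image in $H'$ is closed, and this image does not contain $h'$. The complement of the image maps onto the required neighbourhood of $h$.

For (2), we may assume after an étale base change that $\mathscr T$ is a finite disjoint union of copies of $H$. Then $\mathscr S$ is a finite family of open subsets of $H^{\rm an}$, and all points of $J$ lie in the same number of them. Each of these sets is therefore closed in $J$. ∎

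## 3. Curves with general moduli

We fix an integer $g\geq3$.

### 3.1. The analytic moduli space

**3.1.1.** Let $\overline{\mathcal M}_g$ be the stack of stable curves of genus $g$ over $k^\circ$, and let $\overline M$ be its coarse space. The generic fibre $\overline M_k$ is a normal projective variety. We have a reduction map $\rho$ from $\overline M_k^{\rm an}$ to the special fibre.

The special fibre is irreducible. It is generically smooth, because a general curve has no non-trivial automorphism. There is thus a unique point $\gamma\in\overline M_k^{\rm an}$ which reduces to its generic point, and $\gamma$ is Zariski-generic.

Let $\Omega\subset\overline M_k^{\rm an}$ be the set of points which reduce to a smooth curve. It contains $\gamma$. The function $b$ factors through $\rho$, and it vanishes on $\Omega$.

**3.1.2.** Let $a$ be a closed point of the special fibre. The open set $D_a=\rho^{-1}(a)$ is connected, and $\gamma$ lies in its closure.

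To see this, choose an affine étale chart of $\overline{\mathcal M}_g$ with irreducible special fibre, and a point of this chart over $a$. The chart is smooth over $k^\circ$, so the residue class of this point is an open unit polydisc. This polydisc maps onto $D_a$. Its Gauss points of radius $r<1$ tend, as $r\to1$, to the point which reduces to the generic point of the special fibre of the chart. That point maps to $\gamma$.

**3.1.3.** The Torelli map extends, over $\mathbf Z$, to a morphism from the stack of stable curves to the minimal compactification of $\mathcal A_g$, which is projective [FC90, V.2.3]. It sends a stable curve to the Jacobian of its normalization. We obtain a morphism
$$\lambda\colon\overline M\to\mathbf P^N_{k^\circ}.$$

On each fibre, the image of $\lambda$ has dimension $3g-3$, by Torelli's theorem. The image of the boundary has dimension at most $3g-5$. Indeed, the divisor of curves with an elliptic tail contributes $1+3(g-1)-3$, and the other boundary divisors contribute $3g-6$.

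**3.1.4. Lemma.** *Let $Y$ be an irreducible $k$-variety with a dominant morphism to $\overline M_k$. There is a connected subset of $Y^{\rm an}$ which lies over $\Omega$ and contains every point lying over $\gamma$.*

*Proof.* We use the notation of 1.3.2 with $r=3g-4$. Let $P\subset\mathbf P^N_{K^\circ}$ be defined by the equations $\sum_ju_{ij}T_j=0$. Its two fibres are geometric generic linear subspaces, over $k$ and over $\tilde k$ respectively.

Let $Z\subset Y_K$ be the inverse image of $P_K$. It is irreducible by 1.3.1, so the image of $Z^{\rm an}$ in $Y^{\rm an}$ is connected. By 3.1.3 the special fibre of $P$ does not meet the image of the boundary. Hence the image of $Z^{\rm an}$ lies over $\Omega$.

Let $y\in Y^{\rm an}$ lie over $\gamma$. We may assume that $T_0$ does not vanish identically on the special fibre of $\overline M$. The elements $y_j=(T_j/T_0)(y)$ then belong to $\mathscr H(y)^\circ$, and their residues generate a field of transcendence degree $3g-3$. Lemma 1.3.3 (1), applied to $F=\mathscr H(y)$, gives a point of $Z^{\rm an}$ over $y$. ∎

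### 3.2. The canonical trivialization

**3.2.1. Proposition.** *Let $\mathcal C\to H$ be a family of curves of genus $g$ as in 2.2.1. Suppose that $H$ is smooth and connected, and that the morphism $m\colon H\to\overline M_k$ given by stabilization is dominant. Then $\mathscr T\to H$ has a unique section $\sigma$ such that $\sigma(H(k))\subset\mathscr S$.*

*Proof.* The $k$-points of $\Omega$ are Zariski-dense, so there is $h\in H(k)$ with $b(h)=0$. Two sections as in the statement agree at $h$. They then agree everywhere, since $\mathscr T$ is separated and étale over $H$.

We now prove existence. Choose a dense open subset $H'\subset H$ over which $\mathscr T$ is finite, and on which $m$ lifts to a quasi-finite dominant morphism $H'\to\overline M_k\times\mathbf A^e$ for some $e$.

**Construction of $\sigma$ on $H'$.** There are points of $H'^{\rm an}$ over $\gamma$, and hence points of $\mathscr S$ over them. Let $Y$ be a connected component of $\mathscr T|_{H'}$ whose analytification contains such a point. It is smooth, hence irreducible.

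Over $\Omega$ we have $b=0$, so $\mathscr S$ is open and closed there by 2.2.3. Lemma 3.1.4 shows that *every* point of $Y^{\rm an}$ over $\gamma$ belongs to $\mathscr S$.

Now a geometric fibre of $\mathscr T$ at a point over $\gamma$ contains only one element of $\mathscr S$. So $Y\to H'$ has degree $1$. It defines a section $\sigma$ over $H'$, and $\sigma^{-1}(\mathscr S)$ contains all the points of $H'^{\rm an}$ lying over $\gamma$.

**The section is topological on $H'(k)$.** Let $h\in H'(k)$, and put $a=\rho(m(h))$. Let
$$q\colon W\to\overline M_k\times\mathbf A^e$$
be the normalization of the target in $k(H)$. By Zariski's main theorem, $H'$ is an open subset of $W$.

Let $D\subset(\overline M_k\times\mathbf A^e)^{\rm an}$ be the inverse image of $D_a$. The projection to $\overline M_k^{\rm an}$ has connected fibres, and a continuous section given by the Gauss norm. By 3.1.2, the set $D$ is therefore connected, and its closure contains the Gauss point $\gamma'$ over $\gamma$.

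Let $J'$ be the connected component of $q^{-1}(D)$ which contains $h$. The map $q$ is open and proper, so $q(J')=D$, and the closure of $J'$ contains a point $h_1$ over $\gamma'$. This point is Zariski-generic, so it lies in $H'^{\rm an}$. The set $J=J'\cap H'^{\rm an}$ is connected and dense in $J'$, and $b$ is constant on it.

The open set $\sigma^{-1}(\mathscr S)$ contains $h_1$, so it meets $J$. By 2.2.3 (2) it contains $J$. In particular $\sigma(h)\in\mathscr S$.

**Extension to $H$.** Let $Y_1$ be the connected component of $\mathscr T$ which contains $\sigma(H')$. The morphism $Y_1\to H$ is separated, étale and birational, so it is an open immersion. It remains to show that, for each $h\in H(k)$, some element of $\mathrm S(C_h)$ belongs to $Y_1$.

The $\ell^{b(h)}$ elements of $\mathrm S(C_h)$ extend to pairwise disjoint analytic sections of $\mathscr T^{\rm an}$ over a connected open neighbourhood $U$ of $h$. After shrinking $U$, we may assume that these sections take their values in $\mathscr S$, and that $m(U)\subset D_{\rho(m(h))}$. Then $b$ is constant on $U$, so these sections exhaust $\mathscr S$ over $U$.

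Choose $h'\in U\cap H'(k)$. By the previous step, $\sigma(h')$ lies on one of the sections. That section is connected, so it is contained in $Y_1^{\rm an}$. Its value at $h$ is the required element. ∎

## 4. Complete intersection curves

In this section $X$ is moreover smooth and separably rationally connected, of dimension $n\geq3$.

### 4.1. The universal family

**4.1.1.** There are very free closed immersions $\mathbf P^1\to X$ [Kol96, II.3.14]. Let $\mathcal R$ be a connected component of the smooth scheme which parametrizes them. Since $H^1(\varphi^*T_X(-2))=0$, the map $\varphi\mapsto\varphi'(0)$ from $\mathcal R$ to the total space of $T_X$ is smooth [Kol96, II.3.5]. In particular the evaluation $\varphi\mapsto\varphi(0)$ is smooth. Its image is an open set $U\subset X$, and we fix $x_0\in U(k)$.

Choose a very ample line bundle $\mathscr O(1)$. Let $V_d\subset H^0(X,\mathscr O(d))$ be the space of sections which vanish at $x_0$, and put $\Pi=\mathbf P(V_d)^{n-1}$.

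Let $G_d\subset\Pi$ be the open set of tuples whose zero scheme is a curve which is smooth at $x_0$ and has at most one singular point, this point being a node. We denote by $\mathcal C\to G_d$ the universal curve.

**4.1.2. Lemma.** *For $d$ large, $\Pi\setminus G_d$ has codimension at least $2$, and the fibres of $\mathcal C\to G_d$ are irreducible nodal curves of arithmetic genus $g\geq3$.*

*Proof.* For $d$ large, we can prescribe the $2$-jet of a section in $V_d$ at any point other than $x_0$, its $1$-jets at any two such points, and its differential at $x_0$.

At a given point $x\neq x_0$, a singularity imposes $(n-1)+2$ conditions. A singularity worse than a node imposes at least $n+2$ conditions. Singularities at two given points impose $2n+2$ conditions, and a singularity at $x_0$ imposes $2$. Letting the points vary gives the first assertion.

A member $C$ of $G_d$ is connected, being a complete intersection of ample divisors. Its dualizing sheaf is the restriction of $\omega_X((n-1)d)$, which is very ample for $d$ large. So $g\geq3$. If $C$ were reducible, its only node would be separating. By the residue theorem every section of $\omega_C$ would then vanish there, which is absurd. ∎

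From now on $d$ is large enough for this lemma. This condition does not depend on the ground field.

### 4.2. Attaching rational curves

**4.2.1. Proposition.** *The scheme $\mathscr T$ of the family $\mathcal C\to G_d$ has a section which sends $G_d(k)$ into $\mathscr S$.*

*Proof.* The proof has three steps.

**A stack with general moduli.** Consider the relative Hilbert stack of pairs $(D,\Gamma)$, where $D$ is a stable curve of genus $g$ and $\Gamma$ is a subscheme of $D\times X$. Let $\mathfrak H$ be the open substack defined by the following conditions:

◇ $\Gamma$ is a nodal curve;

◇ the projection $p\colon\Gamma\to D$ satisfies $Rp_*\mathscr O_\Gamma=\mathscr O_D$;

◇ the Hilbert stack is smooth over $\overline{\mathcal M}_{g,k}$ at $(D,\Gamma)$.

The second condition says that $D$ is the stabilization of $\Gamma$. By the third, Proposition 3.2.1 applies to every connected affine étale chart of $\mathfrak H$, for the family of curves $\Gamma\to X$. By uniqueness, the resulting sections glue to a section $\sigma_{\mathfrak H}$ over $\mathfrak H$.

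**Combs.** Let $C$ be a member of $G_d$. Let $p_1,\dots,p_\nu$ be distinct smooth points of $C$, and let $\varphi_i\in\mathcal R$ satisfy $\varphi_i(0)=p_i$. Consider the comb $\Gamma\subset C\times X$ which is the union of the graph of the inclusion and of the curves $\{p_i\}\times\varphi_i(\mathbf P^1)$. It is regularly embedded. Let $\mathscr N$ be its normal bundle.

On each tooth $\mathscr N$ is globally generated. On the handle, it is the sheaf of rational sections of $T_X|_C$ with at most a simple pole at each $p_i$, in the direction $\varphi_i'(0)$. Hence $H^1(\Gamma,\mathscr N)$ is dual to
$$\{\eta\in H^0(C,\Omega_X|_C\otimes\omega_C)\ :\ \eta(p_i)\text{ kills }\varphi_i'(0)\text{ for all }i\}.$$

The curve $C$ is integral and meets $U$. At a point of $U$, the vectors $\varphi'(0)$ fill a dense open subset of the tangent space. So each general tooth lowers the dimension of the space above, as long as this dimension is positive.

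Fix $\nu$ at least equal to the maximum of $h^1(C,T_X|_C)$ on $G_d$. Let $\mathcal K$ be the open subset of the $\nu$-th fibre power of $\mathcal C^{\rm sm}\times_X\mathcal R$ over $G_d$ where the $p_i$ are distinct and $H^1(\Gamma,\mathscr N)=0$. The morphism $\mathcal K\to G_d$ is smooth and surjective. The vanishing of $H^1(\Gamma,\mathscr N)$ implies that the relative Hilbert scheme is smooth at $\Gamma$ [Kol96, I.2]. We thus have a morphism $\mathcal K\to\mathfrak H$.

If $C$ is the geometric generic member of $G_d$, then $C\times_X\mathcal R$ is irreducible. Indeed, 1.3.1 applies away from $x_0$, and the fibre over $x_0$ is nowhere dense because the evaluation map is smooth. So the generic fibre of $\mathcal K\to G_d$ is geometrically irreducible, and $\mathcal K$ is irreducible.

**Descent to $G_d$.** Pull $\sigma_{\mathfrak H}$ back to $\mathcal K$, and restrict the trivializations from the combs to their handles. We get a $G_d$-morphism $\mathcal K\to\mathscr T$ which sends $\mathcal K(k)$ into $\mathscr S$.

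Its image lies in a connected component $Y$ of $\mathscr T$. The separated étale morphism $Y\to G_d$ is surjective. It has degree $1$, since its generic fibre is dominated by a geometrically irreducible variety. It is therefore an isomorphism, and its inverse is the required section. ∎

**4.2.2. Corollary.** *There is a trivialization $\tau$ on $X$ with the following property. For every algebraically closed complete extension $K$ of $k$, every large $d$ and every $h\in G_d(K)$, the restriction of $\tau$ to $C_h$ is topological.*

*Proof.* Fix $d$ and suppose first that $K=k$. The section of 4.2.1 is represented, étale-locally on $G_d$, by trivializations on $\mathcal C$. We rigidify them along the constant section $x_0$, by means of a fixed trivialization at $x_0$. Rigidified trivializations have no non-trivial automorphisms, so they glue to a trivialization on $\mathcal C$.

Let $E\subset(X\setminus\{x_0\})\times\Pi$ be the incidence variety. It is a fibre product of projective bundles over $X\setminus\{x_0\}$. The non-smooth locus of $E\to\Pi$ has codimension $2$ in $E$. By 4.1.2, the part of $E$ lying over $\Pi\setminus G_d$ therefore has codimension at least $2$.

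By Zariski–Nagata purity, applied étale-locally, our trivialization extends to $E$. It descends to $X\setminus\{x_0\}$, because the fibres of $E$ over this variety are proper and simply connected. By purity again it extends to a trivialization $\tau$ on $X$.

On a curve $C_h$ with $h\in G_d(k)$, the trivialization $\tau$ agrees with the one given by 4.2.1 outside the smooth point $x_0$, and hence everywhere. It is thus topological on $C_h$.

The same construction applies to $X_K$, with the pulled-back gerbes. By a theorem of Kollár, a smooth projective separably rationally connected variety over an algebraically closed field has trivial étale fundamental group [Deb03, §3]. So all trivializations on $X_K$ are isomorphic. The one obtained from any $K$ and $d$ is therefore the pull-back of $\tau$. ∎

### 4.3. Detection of local characters

Here we assume that $|k^\times|=\mathbf R_{>0}$. For a point $x$ of an analytic space over a complete extension $F$ of $k$, let $d_F(x)$ be the transcendence degree of $\widetilde{\mathscr H(x)}$ over $\tilde F$. Let $s$ be a non-zero local character on $X^{\rm an}$.

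**4.3.1. Lemma.** *The support of $s$ contains a point $x$ with $d_k(x)=n$.*

*Proof.* Let $y$ be a point of the support for which $e=d_k(y)$ is maximal, and suppose that $e<n$. Choose functions $t_1,\dots,t_{n-1}$ on a Zariski neighbourhood of $y$ such that the residues of $t_1(y),\dots,t_e(y)$ form a transcendence basis of $\widetilde{\mathscr H(y)}$ over $\tilde k$.

Let $z_1,\dots,z_n$ be étale coordinates near $y$. Replace each $t_i$ by $t_i+cz_i$, for a small and general $c\in k$. This does not change the residues above, and it makes the morphism $t=(t_1,\dots,t_{n-1})$ smooth at $y$.

Near $y$, the fibre of $t$ is a smooth curve over $F=\mathscr H(t(y))$. We have $d_k(t(y))=e$, and so $d_F(y)=0$. On a neighbourhood of $y$ in this curve, $s$ is represented by a $\Lambda$-torsor $P$. Since $\ell$ is prime, a point belongs to the support of $s$ if and only if its fibre in $P$ consists of one $\Lambda$-fixed point.

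Let $y'$ be the point of $P$ over $y$. It has type 1 or 4 on the smooth curve $P$, so it is an endpoint of a neighbourhood which is a tree. The $\Lambda$-translates of a short segment issuing from $y'$ therefore meet in a non-degenerate segment $I$ issuing from $y'$.

The group $\Lambda$ preserves $I$ and fixes an endpoint of it. Being finite, it fixes $I$ pointwise. An interior point of $I$ has type 2, so its image $y_1$ lies in the support of $s$ and satisfies $d_k(y_1)=e+1$. This contradicts the choice of $y$. ∎

**4.3.2. Proposition.** *For every large $d$, there are an algebraically closed complete extension $K$ of $k$ and a point $h\in G_d(K)$ such that $s$ is non-zero on $C_h^{\rm an}$.*

*Proof.* Take $x$ as in 4.3.1, and put $F=\mathscr H(x)$. The point $x$ is Zariski-generic, and $\tilde F$ is finitely generated of transcendence degree $n$. Let $L/F$ be the cyclic extension of degree $\ell$ defined by $s(x)$. The degree of $\tilde L/\tilde F$ is $1$ or $\ell$, so $\Omega_{\tilde L/\tilde F}$ has dimension at most $1$.

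Choose finitely many rational functions on $X$, of absolute value at most $1$ at $x$, whose residues generate $\tilde F$. For $d$ large they can be written $y_j=e_j/e_0$, with $e_0$ and the $e_j$ in $V_d$. After adding suitably scaled sections, we may assume that $e_0,\dots,e_N$ span $V_d$ and that all the $y_j=(e_j/e_0)(x)$ belong to $F^\circ$.

We use 1.3.2 with $r=n-1$. The $n-1$ sections $\sum_ju_{ij}e_j$ define a $K_0$-point $h$ of $\Pi$. It lies over the generic point, and hence in $G_d$. By construction, the inclusion $F\subset F'$ defines an $F'$-point of $C_h$ lying over $x$.

The $d\tilde y_j$ span a subspace of dimension at least $n-1$ in $\Omega_{\tilde L/\tilde k}$. Lemma 1.3.3 (2) thus applies to $L$, and $L'=L\otimes_FF'$. It shows that
$$L'\otimes_{K_0}\overline{K_0}\ \big/\ F'\otimes_{K_0}\overline{K_0}$$
is an extension of fields, of degree $\ell$.

Both fields are algebraic over $F'$. So $s(x)$ remains non-zero over the completion $F''$ of the smaller one. The field $F''$ contains $K$, and it defines a point of the $K$-analytic curve $C_h^{\rm an}$ at which $s$ does not vanish. ∎

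## 5. The homotopy type of $X^{\rm an}$

The field $k$ is again arbitrary. We denote by $X$ a smooth projective separably rationally connected $k$-variety.

### 5.1. Coverings and rational cohomology

**5.1.1. Proposition.** *The space $X^{\rm an}$ is simply connected, and $H^i(X^{\rm an},\mathbf Q)=0$ for $i>0$.*

*Proof.* We first treat algebraically closed fields.

**The case where $k$ is algebraically closed.** On the scheme of very free curves sending $\infty$ to a suitable fixed point, evaluation at $0$ is smooth. Take an étale multisection and pass to its Galois closure. We obtain a dense open set $U\subset X$, a connected Galois étale cover $Y\to U$, and a morphism $Y\times\mathbf P^1\to X$. This morphism restricts to $Y\to X$ at $0$, and it is constant at $\infty$.

The Gauss norms of radius $r\in[0,\infty]$ give a homotopy between the sections $0$ and $\infty$. So $Y^{\rm an}\to X^{\rm an}$ is null-homotopic.

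The space $U^{\rm an}$ is the quotient of $Y^{\rm an}$ by a finite group. Its rational cohomology therefore injects into that of $Y^{\rm an}$. By 1.1.1 (c), the rational cohomology of $X^{\rm an}$ vanishes in positive degrees.

The universal covering of $X^{\rm an}$ remains connected over $U^{\rm an}$, and $Y^{\rm an}$ lifts to it. The lift is open and proper, so it is onto the part lying over $U^{\rm an}$. Hence the covering is finite. By GAGA it comes from a finite étale cover of $X$, which is trivial by the theorem of Kollár quoted in 4.2.2.

**The general case.** Take $k'$ as in 1.1.1 (b). By the first case, $X_{k'}^{\rm an}$ is simply connected and rationally acyclic. For every intermediate field $k''$, the space $X_{k''}^{\rm an}$ is a quotient of $X_{k'}^{\rm an}$ by a finite group. It is thus rationally acyclic, and has Euler characteristic $1$.

The space $X_{k'}^{\rm an}$ lifts to the universal covering of $X^{\rm an}$, and maps onto it as before. This covering is therefore $X_{k''}^{\rm an}$ for some $k''$. Comparing Euler characteristics shows that it has degree $1$. ∎

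### 5.2. The main theorems

**5.2.1. Theorem.** *If $k$ is algebraically closed, then $X^{\rm an}$ is 2-connected and its reduced homology groups are finite.*

*Proof.* By 1.1.1 (a), 5.1.1 and the Hurewicz theorem, it is enough to show that $H^2(X^{\rm an},\mathbf Z/\ell)=0$ for every prime $\ell$.

By 1.1.1 (b) we may enlarge $k$ so that $|k^\times|=\mathbf R_{>0}$. Since $X$ is a retract of $X\times\mathbf P^3$, we may also assume that $\dim X\geq3$.

Let $\alpha\in H^2(X^{\rm an},\mathbf Z/\ell)$, and let $\tau$ be the trivialization given by Corollary 4.2.2. The local character $s_\tau$ vanishes on $C_h^{\rm an}$ for every $K$, every large $d$ and every $h\in G_d(K)$. By Proposition 4.3.2 it is zero. So $\tau$ is topological, and $\alpha=0$ by 2.1.2. ∎

**5.2.2. Theorem.** *If $\dim X\leq3$, then $X^{\rm an}$ is contractible.*

*Proof.* Suppose first that $k$ is algebraically closed. Since $X^{\rm an}$ has dimension at most $3$, its homology vanishes in degrees greater than $3$, and $H_3(X^{\rm an},\mathbf Z)$ is torsion-free. By 5.2.1 this group is finite, hence zero, and $X^{\rm an}$ is 2-connected. Whitehead's theorem shows that it is contractible.

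In general, take $k'$ as in 1.1.1 (b). Then $X^{\rm an}$ is the quotient of the compact contractible space $X_{k'}^{\rm an}$ by a finite group. By Smith theory and transfer, the quotient of a compact acyclic space by a finite group is acyclic for Čech cohomology [Bre72, Chapter III, §7]. So $X^{\rm an}$ is acyclic. It is simply connected by 5.1.1, and therefore contractible. ∎

**5.2.3. Theorem.** *Let $f\colon Y\to Z$ be a dominant morphism of smooth connected projective $k$-varieties. Suppose that its generic fibre is smooth, separably rationally connected and of dimension at most $3$. Then $Y^{\rm an}\to Z^{\rm an}$ is a homotopy equivalence.*

*Proof.* There is a dense open set $U\subset Z$ over which $f$ is smooth with separably rationally connected fibres [Kol96, IV.3.11]. By 1.1.1 (c) it suffices to consider the proper map $Y_U^{\rm an}\to U^{\rm an}$. Its fibres are contractible, by Theorem 5.2.2 applied over the fields $\mathscr H(z)$.

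A covering of $Y_U^{\rm an}$ is trivial on each fibre. By properness it is trivial over a neighbourhood of each point of $U^{\rm an}$, so it comes from a unique covering of $U^{\rm an}$. The map is thus an isomorphism on fundamental groups.

By proper base change, it is also an isomorphism on cohomology with arbitrary local coefficients. We conclude by 1.1.1 (a) and Whitehead's theorem. ∎

**5.2.4. Remark.** By 1.1.1 (c), the proof of 5.2.3 can be iterated. It gives contractibility, in any dimension, for a smooth projective variety whose function field is obtained from $k$ by successive extensions, each of which is the function field of a smooth projective separably rationally connected variety of dimension at most $3$.
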